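# Closed Uniformly Levi Degenerate Hypersurfaces in Complex Projective Space

Claude

*Autonomous unpublished manuscript*

*We show that for every finite $r$ and infinitely many $n$ the space $\mathbb{CP}^n$ contains a pseudoconvex domain with $C^r$ boundary whose Levi form has rank $n-2$ at every point. In particular, a pseudoconvex domain in projective space need not have a strictly pseudoconvex boundary point.*

## 1. Introduction

Let $M=\{\rho=0\}$ be a real hypersurface of class $C^2$ in a complex manifold of dimension $n$. Its Levi form is the restriction of $\partial\bar\partial\rho$ to the complex tangent bundle $H(M)$. The hypersurface is called *uniformly Levi degenerate of rank $m$* if this form has the same rank $m<n-1$ at all points. A sufficiently smooth hypersurface of this kind is foliated by complex manifolds of dimension $n-1-m$ (see [F]). For $m=0$ it is called Levi-flat.

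The local geometry of such hypersurfaces has been studied extensively. Following work of Ebenfelt [E] and Fels–Kaup [FK], Isaev and Zaitsev [IZ] reduced five-dimensional 2-nondegenerate structures of rank 1 to absolute parallelisms. Cartan connections, higher dimensions and symmetry bounds are treated, for instance, in [MS], [PZ], [St].

Much less is known about where *closed* uniformly Levi degenerate hypersurfaces can occur. In a Stein manifold every closed hypersurface has a strictly pseudoconvex point, so the first natural ambient space is $\mathbb{CP}^n$. For $n\ge3$ it contains no closed Levi-flat hypersurface. This was proved by Lins Neto [LN] in the real-analytic case, by Siu [Siu] in the smooth case, and by Cao and Shaw [CS] in the Lipschitz case. For higher ranks there is a conditional result of Fu–Shaw [FS] and Adachi–Brinkschulte [AB]: a pseudoconvex domain whose Diederich–Fornæss index exceeds $1-1/n$ has a strictly pseudoconvex boundary point. To our knowledge it has been open whether $\mathbb{CP}^n$ contains any closed everywhere Levi degenerate hypersurface of class $C^2$.

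The main result of this paper is that it does. *For every $r$ and every sufficiently large $n\equiv2\pmod 3$, there is a pseudoconvex domain in $\mathbb{CP}^n$ whose boundary is of class $C^r$ and uniformly Levi degenerate of rank $n-2$* (see Theorem 5.3). Thus the nonexistence theorem for rank $0$ does not extend to all ranks. The dimension in our construction grows with $r$. We do not settle the case of $C^\infty$ boundaries or that of small $n$, and we do not determine whether the examples are finitely nondegenerate.

We start with a model, namely the boundary of a flat ball bundle over a compact Riemann surface (see Section 2). Such bundles were studied in [DO], [Se], [ALS], and we obtain ours from the theory of Hitchin [H] and Simpson [Sim]. In Section 3 we show that under two conditions the model survives small perturbations of the ambient complex structure. This requires solving a fully nonlinear equation that is elliptic only along the leaves. Its linearization appears in [BI] in the Levi-flat case. We use Bernstein's method and elliptic regularization. As in the linear theory of [KN], a dissipative term controls finitely many derivatives, and here that term comes from the contraction of holonomy.

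In Section 4 we verify the two conditions for a bundle over a quotient of a generalized Fermat curve. In Section 5 we recover the model as a rescaled limit of thin tubes around almost holomorphic surfaces in $\mathbb{CP}^n$. Applications are given in Section 6.

## 2. The model

Let $\Sigma$ be a compact connected Riemann surface and $\nu$ a holomorphic vector bundle on $\Sigma$ of rank $n-1\ge2$. In a local coordinate $\zeta$ we identify forms with their coefficients and integrate with respect to Lebesgue measure. Let $h$ be a Hermitian metric on $\nu$ with Chern connection $\nabla$ and curvature $R:=[\nabla_\zeta,\nabla_{\bar\zeta}]$. For a $\nu$-valued $(0,1)$-form $\beta$, define a $\nu^*$-valued $(1,0)$-form $\Phi$ by $\Phi(z):=\langle z,\beta\rangle$.

On $\mathbb W:=\nu\oplus\mathbb C$ consider the Hermitian form $Q(z,t):=|z|^2-|t|^2$ and the connection
$$D_{\bar\zeta}(z,t)=(\nabla_{\bar\zeta}z+t\beta,\ t_{\bar\zeta}),\qquad D_\zeta(z,t)=(\nabla_\zeta z,\ t_\zeta+\Phi(z)).\tag{2.1}$$
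This is the Chern connection of $Q$ for the holomorphic structure $D_{\bar\zeta}$. Its curvature has diagonal blocks $R-\beta\otimes\Phi$, $|\Phi|^2$ and off-diagonal blocks $\nabla_\zeta\beta$, $-\nabla_{\bar\zeta}\Phi$. Hence the curvature is scalar if and only if $\Phi$ is holomorphic and
$$R=\beta\otimes\Phi+|\Phi|^2\,\mathrm{id}.\tag{2.2}$$

Set $\mu:=\deg\nu/n$. We call $\Phi\in H^0(K_\Sigma\otimes\nu^*)$ *stable* if

- $\deg\nu'<\mu\operatorname{rk}\nu'$ for every nonzero holomorphic subbundle $\nu'\subset\ker\Phi$, and
- $\deg\nu'<\mu(\operatorname{rk}\nu'+1)$ for every holomorphic subbundle $\nu'\ne\nu$.

This is stability of the system of Hodge bundles $\Phi:\nu\to\mathcal O\otimes K_\Sigma$, and (2.2) is Hitchin's equation with the metric on $\mathcal O$ normalized to $1$. By [H], [Sim], for stable $\Phi$ equation (2.2) has a unique solution $h$. From now on $\Phi$ is stable and $h$ is this solution.

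The bundle $\mathbb P(\mathbb W)$ is then flat, with monodromy group $\Gamma\subset\mathrm{PU}(n-1,1)$. Its open subset $\{t\neq0\}$ is the total space of $\nu$ with a new complex structure $J_0$, in which a section $z$ is holomorphic if and only if $\nabla_{\bar\zeta}z=-\beta$. Our model is the hypersurface
$$M_0:=\{|z|=1\}\subset(\nu,J_0).$$

Near $M_0$, flat trivializations give holomorphic coordinates $(\zeta,w)$ in which $M_0=\{|w|=1\}$. We call them *flat charts*. Thus the Levi form of $M_0$ is nonnegative of rank $n-2$. Its leaves are the curves $w=\mathrm{const}$, that is, the solutions of
$$\nabla_{\bar\zeta}z=-\beta,\qquad \nabla_\zeta z=\Phi(z)z.\tag{2.3}$$
All $\zeta$-derivatives on $M_0$ will be taken along the leaves.

In a flat chart write $|w|^2-1=e^{\ell}(|z|^2-1)$. Then $e^\ell=|t|^2$, where $t$ is the last component in $\nu\oplus\mathbb C$ of the vector with flat coordinates $(w,1)$. Formulas (2.1), (2.3) give
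$$\ell_\zeta=-\Phi(z),\qquad \ell_{\zeta\bar\zeta}=|\Phi|^2.\tag{2.4}$$
Let $\mathcal N\simeq T(M_0)/H(M_0)$ be the real normal bundle of $M_0$. Using the defining function $|z|^2-1$, we identify its sections with functions $u$. In a flat chart the same section has coefficient $e^\ell u$. We call $u\in C^2(M_0)$ a *Jacobi field* if $(e^\ell u)_{\zeta\bar\zeta}=0$.

Suppose that a finite group $F$ acts holomorphically on $(\Sigma,\nu)$ and preserves $\Phi$. By uniqueness it preserves $h$. We will use two conditions.

**(A$_s$)** There is $\chi\in C^\infty(M_0)$ such that $\psi:=s\ell+\chi$ satisfies $|\psi_\zeta|^2<\psi_{\zeta\bar\zeta}$.

**(B)** Every $F$-invariant Jacobi field vanishes.

Condition (A$_s$) says that the positive section $e^{-\psi}$ of $\mathcal N^{-s}$ is strictly superharmonic along the leaves. It implies (A$_{s'}$) for $0<s'<s$. The next two lemmas reduce (B) to a finite-dimensional condition.

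**Lemma 2.1.** *On each fiber of $M_0\to\Sigma$, a Jacobi field is the restriction of a Hermitian form on $\mathbb W$.*

**Proof:** We first show that $\Gamma$ is Zariski dense. Otherwise it fixes a point of the sphere or preserves a proper totally geodesic submanifold $Y$ of the ball, possibly a point. Any such $Y$ is complex or totally real (see [CG]).

A fixed point on the sphere gives a global solution $z$ of (2.3). Then $(\Phi(z))_{\bar\zeta}=-|\Phi|^2$, contrary to Stokes' theorem.

In the second case, view the zero section of $\nu$ as an equivariant map $f$ from the universal cover of $\Sigma$ to the ball. By (2.1) it is antiholomorphic with derivative $\beta\not\equiv0$. The function $\operatorname{dist}(f,Y)^2$ is subharmonic on $\Sigma$, hence constant. It is zero because $\operatorname{dist}(\cdot,Y)^2$ is strictly convex off $Y$. So $Y$ is complex, and its orthogonal complement is a nonzero $D$-parallel subbundle of $\mathbb W$ contained in $\nu$. By (2.1) this subbundle lies in $\ker\Phi$ and has slope $\mu$, contrary to stability.

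Now let $u$ be a Jacobi field. On each fiber sphere it is the Hamiltonian of a contact vector field $X$. Let $\Theta$ be the Lie derivative of the CR structure along $X$. It is an antilinear endomorphism of the contact distribution, and in a flat chart it is harmonic in $\zeta$. Its norm is invariant under $\mathrm{PU}(n-1,1)$. By the maximum principle, the set where $|\Theta|$ is maximal is a union of leaves along which $\Theta$ is constant. So if $\Theta\not\equiv0$, we obtain a nonempty closed $\Gamma$-invariant subset of the sphere on which $\Theta$ is nonzero and $\Gamma$-invariant.

This subset contains a fixed point of every loxodromic $g\in\Gamma$. Let $\lambda_\pm$ be the eigenvalues of a lift of $g$ to $\mathrm U(n-1,1)$ that lie off the unit circle, and let $\lambda_i$ be the others. At the fixed point, $g$ acts on the contact plane with eigenvalues $\lambda_i/\lambda_\pm$. Commutation with a nonzero antilinear map forces $\lambda_i\lambda_k=\lambda_+\lambda_-$ for some $i,k$. Thus $\operatorname{Sym}^2g$ has a repeated eigenvalue. This is a proper algebraic condition, whereas the loxodromic elements of a Zariski dense subgroup are Zariski dense [BL].

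Hence $\Theta\equiv0$. Therefore $X\in\mathfrak{su}(n-1,1)$ on each fiber; for $X$ of class $C^1$, smooth first by convolution over $\mathrm U(n-1)$. The Hamiltonians of these fields are Hermitian forms. $\square$

The solution of (2.2) depends smoothly on $\Phi$. Indeed, if the metric varies by a self-adjoint endomorphism $\gamma$, the linearization of (2.2) is the operator of index zero
$$\gamma\mapsto-\nabla_{\bar\zeta}\nabla_\zeta\gamma+\gamma\beta\otimes\Phi+\Phi(\gamma\beta)\,\mathrm{id}.\tag{2.5}$$
For $\gamma$ in its kernel, take the trace and also pair with $\gamma$. This gives
$$\int\Big(|\nabla_\zeta\gamma|^2-\frac1n|(\operatorname{tr}\gamma)_\zeta|^2+|\gamma\beta|^2\Big)=0.$$
Since $\operatorname{rk}\nu=n-1$, it follows that $\gamma$ is parallel and $\gamma\beta=0$. If $\gamma\ne0$, its image is a subbundle of $\ker\Phi$ of slope $\mu$, which is impossible. So (2.5) is invertible.

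Set $V:=H^0(K_\Sigma\otimes\nu^*)^F$. On the stable part of $V$ we obtain a smooth map
$$\mathcal B:\Phi\mapsto[\beta]\in H^1(\nu)^F=V^*.$$

**Lemma 2.2.** *If $H^0(\nu)^F=0$ and $d\mathcal B$ is injective at $\Phi$, then* (B) *holds.*

**Proof:** By Lemma 2.1, an invariant Jacobi field is an invariant field $\dot Q$ of Hermitian forms, defined modulo $Q$. In a flat chart $\dot Q_{\zeta\bar\zeta}$ is a multiple of $Q$. So the Chern connection of $Q+\varepsilon\dot Q$ on the fixed holomorphic bundle $\mathbb W$ has scalar curvature to first order in $\varepsilon$.

Modulo $Q$, the form $\dot Q$ is tangent to a family $|z-\varepsilon t\xi|^2_{h_\varepsilon}-|t|^2$, where $\xi$ is an invariant section of $\nu$. In the variables $(z-\varepsilon t\xi,t)$, the Chern connection is (2.1) with the data $h_\varepsilon$ and $\beta+\varepsilon\bar\partial\xi$. Hence $\dot\Phi\in V$, and (2.2) holds to first order. It follows that $d\mathcal B(\dot\Phi)=[\bar\partial\xi]=0$, so $\dot\Phi=0$. Invertibility of (2.5) gives $\dot h=0$. Then $\bar\partial\xi=\dot\beta=0$, so $\xi=0$. $\square$

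## 3. Perturbations of the model

For a small function $u$ on $M_0$ set
$$\Omega_u:=\{|z|^2<1+u(z/|z|)\}\subset\nu,$$
with the zero section included.

**THEOREM 3.1.** *Let $r\ge6$ and assume* (A$_{2r}$) *and* (B). *Let $J$ be an $F$-invariant complex structure on $\{|z|<2\}$ that is sufficiently $C^\infty$-close to $J_0$. Then there is $u\in C^r(M_0)$ with $|u|<1/2$ such that the Levi form of $\partial\Omega_u$ with respect to $J$ is everywhere nonnegative of rank $n-2$.*

Fix $F$-invariant metrics, with the one on $\Sigma$ conformal. Let $\Delta_\Sigma$ be the Laplacian of $\Sigma$, acting along the leaves, and $\Delta$ the Laplacian of $M_0$. We write $\|\cdot\|_j$ for the $C^j$-norm.

For $J$ near $J_0$ and $\|u\|_2$ small, the Levi form of $|z|^2-1-u$ on $\partial\Omega_u$ has $n-2$ positive eigenvalues and one simple eigenvalue near $0$. Denote the latter by $-\mathcal F_J(u)$. It is a smooth function of the 2-jet of $u$.

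The complex tangent space depends only on the 1-jet of $u$. Hence the symbol of $\mathcal F_J$, that is, its derivative with respect to the second derivatives of $u$, is a positive multiple of $e\otimes e+Je\otimes Je$. Here $e$ is the corresponding eigenvector. In particular, the symbol is always nonnegative of rank 2.

In a flat chart, $\partial\Omega_u$ is given by $|w|^2-1=e^\ell u$. The contribution of $\partial\bar\partial|w|^2$ to the small eigenvalue is quadratic in $u$. So, after multiplying $\mathcal F_J$ by a fixed positive function, the linearization of $\mathcal F_{J_0}$ at $0$ is
$$\mathcal Lu:=e^{-\ell}\Delta_\Sigma(e^\ell u).$$

**Lemma 3.2.** *Let $j\ge3$ and $K>0$, and assume* (A$_{2j-2}$) *and* (B). *There are $\delta,C>0$ with the following property. Let $\mathcal G$ be a smooth function on a fixed neighborhood of the zero section in the space of 2-jets on $M_0$, such that*

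(i) *$\mathcal G(0)=0$ and $\|\mathcal G\|_{j+2}\le K$;*

(ii) *the symbol of $\mathcal G$ is everywhere nonnegative of rank 2;*

(iii) *the coefficients of $d\mathcal G(0)-\mathcal L$ have $C^j$-norm at most $\delta$.*

*Then for $0\le\eta\le\delta$ and every smooth $F$-invariant $u$ with $\|u\|_j\le\delta$,*
$$\|u\|_j\le C\|\mathcal G(u)+\eta\Delta u\|_j.$$

**Proof:** Below, $c$ and $C$ denote positive constants independent of $\delta$ and $\eta$.

*Step 1: a metric on jets.* Call a vector bundle over $M_0$ *flat* if it is given in flat charts by transition functions independent of $\zeta$. For a Euclidean metric on such a bundle, the expression
$$\Delta_\Sigma|Y|^2-2\langle\Delta_\Sigma Y,Y\rangle$$
is a quadratic form $\mathcal Q$ in $Y$ and its leafwise differential $Y'$. Call the metric *good* if $\mathcal Q$ is positive definite.

Suppose a flat subbundle has a good metric, and let $\pi$ be the projection to the quotient. Then any extension of the metric satisfies
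$$\mathcal Q(Y,Y')\ge c(|Y|^2+|Y'|^2)-C(|\pi Y|^2+|\pi Y'|^2).\tag{3.1}$$
If the quotient also has a good metric, adding a large multiple of it produces a good metric on the whole bundle.

Let $\mathcal J^j$ be the flat bundle of $j$-jets of sections of $\mathcal N$ along the fibers of $M_0\to\Sigma$, and let $H$ be the contact distribution of these fibers. The kernel of $\pi:\mathcal J^j\to\mathcal J^{j-1}$ has a flat filtration with quotients
$$\operatorname{Sym}^aH^*\otimes\mathcal N^{1-b},\qquad a+b=j.$$
The Levi form gives each quotient a flat positive quadratic form $|Y|_0^2$ with values in $\mathcal N^{-s}$, where $s=a+2b-2\in[1,2j-2]$.

Take $W=e^{-\psi}$ from (A$_s$). For the metric $|Y|_0^2/W$ we have
$$\mathcal Q=\frac2W\,\big|Y'-Y(\log W)'\big|_0^2-\frac{\Delta_\Sigma W}{W^2}\,|Y|_0^2,$$
so this metric is good. Therefore $\ker\pi$ has a good metric, and $\mathcal J^j$ has a metric $|\cdot|_*$ satisfying (3.1).

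*Step 2: the differentiated equation.* Put $g:=\mathcal G(u)+\eta\Delta u$. We work in a flat chart and represent $u$ and $g$ by their coefficients there. Let $\mathbf u$ and $\mathbf u'$ be the full jets of $u$ of orders $j$ and $j-1$, and let $\mathbf v\in\mathcal J^j$ be its jet along the fibers.

Let $\mathsf a^{kl}$ and $\mathsf b^k$ be the derivatives of $\mathcal G$ with respect to $\partial_{kl}u$ and $\partial_ku$, evaluated on $u$. Then $\mathsf b=O(\delta)$. By (ii), $\mathsf a=\sum_{\alpha=1}^2X_\alpha\otimes X_\alpha$. Here $X_1,X_2$ can be chosen $C\delta$-close in $C^1$ to an orthonormal frame of $\Sigma$ lifted to the leaves. With $\mathsf g^{kl}$ the symbol of $\Delta$, set
$$\Lambda:=(\mathsf a^{kl}+\eta\mathsf g^{kl})\partial_{kl}+\mathsf b^k\partial_k,\qquad |\mathsf DY|^2:=\sum_\alpha|X_\alpha Y|^2+\eta|dY|^2.$$

For $|\gamma|=j\geq 3$ the chain rule gives
$$\partial^\gamma\mathcal G(u)=(\mathsf a^{kl}\partial_{kl}+\mathsf b^k\partial_k)\partial^\gamma u+2\sum_{i,\alpha}\gamma_i(\partial_iX_\alpha^l)\,X_\alpha\partial_l\partial^{\gamma-e_i}u+R_\gamma,$$
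where $R_\gamma$ depends only on $\mathbf u$ and $|R_\gamma|\le C|\mathbf u|$. Thus every derivative of order $j+1$ in the sum is taken along some $X_\alpha$. Commuting $\partial^\gamma$ with $\eta\Delta$ costs at most $C\sqrt\eta\,|\mathsf D\mathbf u|+C\eta|\mathbf u|$. For $|\gamma|<j$, the difference $\Lambda\partial^\gamma u-\partial^\gamma g$ depends only on $\mathbf u$.

Derivatives along the fibers commute with $\Delta_\Sigma$. For such derivatives, the coefficients of all these error terms are therefore $O(\sqrt\delta)$, by (i) and (iii). Hence
$$\begin{aligned}
|\Lambda\mathbf u|&\le C(|\mathsf D\mathbf u|+|\mathbf u|+\|g\|_j),\\
|\Lambda\mathbf u'|&\le C(|\mathbf u|+\|g\|_j),\\
|\Lambda\mathbf v|&\le C\sqrt\delta\,(|\mathsf D\mathbf u|+|\mathbf u|)+C\|g\|_j.
\end{aligned}$$

*Step 3: the maximum principle.* Use fixed global metrics for $\mathbf u$ and $\mathbf u'$. Apply (3.1) with $Y=\mathbf v$ and $Y'=(X_1\mathbf v,X_2\mathbf v)$. For small $\delta$ we obtain
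$$\begin{aligned}
\Lambda|\mathbf u|^2&\ge c|\mathsf D\mathbf u|^2-C(|\mathbf u|^2+\|g\|_j^2),\\
\Lambda|\mathbf u'|^2&\ge c|\mathsf D\mathbf u'|^2-C|\mathbf u'|(|\mathbf u|+\|g\|_j),\\
\Lambda|\mathbf v|_*^2&\ge c|\mathbf v|^2-C(|\mathbf u'|^2+|\mathsf D\mathbf u'|^2+\|g\|_j^2)-C\delta(|\mathsf D\mathbf u|^2+|\mathbf u|^2).
\end{aligned}$$
Every component of $\mathbf u$ is either a component of $\mathbf v$ or a leafwise derivative of a component of $\mathbf u'$. Hence $|\mathbf u|\le C(|\mathbf v|+|\mathsf D\mathbf u'|)$ for small $\delta$.

Consider the global function
$$Z:=|\mathbf v|_*^2+A|\mathbf u'|^2+\theta|\mathbf u|^2.$$
Choose first $A$ large, then $\theta$ small, then $\delta$ small. The three inequalities give
$$\Lambda Z\ge c|\mathbf u|^2-C(|\mathbf u'|^2+\|g\|_j^2).$$
At a maximum point of $Z$ we have $\Lambda Z\le0$. Since $Z$ is comparable to $|\mathbf u|^2$, it follows that
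$$\|u\|_j\le C(\|u\|_{j-1}+\|g\|_j).\tag{3.2}$$

*Step 4: removal of the lower-order term.* If the lemma fails, there is a sequence of data with $\delta_k\to0$ and $\|g_k\|_j/\|u_k\|_j\to0$. A subsequence of $u_k/\|u_k\|_j$ converges in $C^{j-1}$ to an invariant function $u$ with $\mathcal Lu=0$. By (3.2), $u\ne0$. This contradicts (B). $\square$

**Proof of Theorem 3.1:** Let $j:=r+1$ and $\mathcal G:=\mathcal F_J-\mathcal F_J(0)$. Fix a small $\eta>0$ and consider the elliptic equations
$$\mathcal G(u)+\eta\Delta u=-t\,\mathcal F_J(0),\qquad0\le t\le1,\tag{3.3}$$
for smooth invariant $u$ with $\|u\|_j<\delta'$.

If $\delta'$ is small and $J$ is close to $J_0$, Lemma 3.2 applies to $\mathcal G$. Since $j\ge7$, it also applies, with $3$ in place of $j$, to the linear operator $d\mathcal G(u)$.

The first application gives $\|u\|_j\le C\|\mathcal F_J(0)\|_j\le\delta'/2$. By elliptic regularity, the set of $t$ for which (3.3) is solvable is therefore closed. The second application shows that the linearization of (3.3) is injective on invariant functions. It has index zero there, being equivariantly homotopic to $\Delta$ through elliptic operators. So the set is also open. It contains $0$, hence also $1$.

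Now let $\eta\to0$. A subsequence of the solutions converges in $C^r$ to a function $u$ with $\mathcal F_J(u)=0$. $\square$

## 4. A model over a Fermat curve

Let $n+1=3N$ with $N$ large, and set $\omega:=e^{2\pi i/3N}$. Let $S\subset\mathbb{CP}^n$ be the curve
$$[z_0^4:\dots:z_n^4]=[x-1:x-\omega:\dots:x-\omega^n],\qquad x\in\mathbb{CP}^1.$$
It is the preimage of a line $\mathbb P(E_0)$ under the fourth power map. This line meets the coordinate hyperplanes at distinct points. Hence $S$ is smooth and connected, and each of its points has at most one zero coordinate.

For $i\in\mathbb Z/3$ set $y_i:=\prod_{k\equiv i\ (3)}z_k$. Let $T$ be the group of diagonal unitary projective transformations that preserve $[y_0:y_1:y_2]$. It is a torus with Lie algebra
$$\mathfrak t=\Big\{\theta\in\mathbb R^{n+1}:\sum_{k\equiv i\ (3)}\theta_k=0\ \text{ for all } i\Big\},$$
and it acts freely on points with at most one zero coordinate. Let $T_p$ denote its $p$-torsion subgroup. Define
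$$\Sigma:=S/T_4,\qquad\nu:=N_{S/\mathbb{CP}^n}/T_4 .$$
The shift $(\sigma z)_k=z_{k-1}$ normalizes $T$ and acts on $S$, covering $x\mapsto\omega x$. We take $F:=\langle\sigma\rangle$.

The map $x:\Sigma\to\mathbb{CP}^1$ is a Galois cover of degree 16. It is obtained by adjoining the ratios of the $y_i$, where $y_i^4=x^N-\omega^{iN}$. The quotient $\Sigma':=\Sigma/\langle\sigma^3\rangle$ is the smooth plane quartic $\sum_i\omega^{iN}y_i^4=0$. The map $\Sigma\to\Sigma'$ is totally ramified where $x\in\{0,\infty\}$ and unramified elsewhere.

The power map is transversal to the line, so
$$\nu=L\otimes E,\qquad L:=x^*\mathcal O(1),\qquad E:=\mathbb C^{n+1}/E_0 .$$
Here $E=\bigoplus E_k$ is a sum of $n-1$ distinct characters of $F$, none of which occurs in $E_0$. Accordingly, $V=\bigoplus V_k$.

**Lemma 4.1.** *For large $N$ there is a stable $\Phi\in V$ satisfying* (B).

**Proof:** Every meromorphic function $f$ on $\Sigma$ of degree at most 16 lies in $\mathbb C(x)$. Indeed, the field $\mathbb C(x,f)$ has genus at most $15^2$ by Castelnuovo's inequality. On the other hand, every larger intermediate field than $\mathbb C(x)$ contains some $(y_i/y_k)^2$ with $i\neq k$, and so has genus at least $N-1$. It follows that $\Sigma$ has gonality 16 and $H^0(L)=E_0^*$. In particular,
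$$H^0(\nu)^F=\operatorname{Hom}_F(E_0,E)=0.$$

Next, every $V_k$ is nonzero. The forms
$$\frac{x^i\,dx}{y_0^3y_1^3y_2^2},\qquad 0\le i<N,$$
are holomorphic and vanish where $x=\infty$. They realize all characters of $\langle\sigma^3\rangle$. Their span and its images under $\sigma$ and $\sigma^2$ belong to different characters of the Galois group. So $H^0(K_\Sigma\otimes L^{-1})$ contains the regular representation of $F$.

Every $\Phi\in V^\circ:=\prod(V_k\setminus0)$ is stable. To see this, note that $\mu=16-16/n$ and that every subbundle of $\nu$ has slope at most 16. This gives the second stability condition. Now let $0\neq L\otimes E'\subset\ker\Phi$. The subbundle $E'$ of the trivial bundle $E$ is not constant, because $\Phi:E\to H^0(K_\Sigma\otimes L^{-1})$ is injective. Hence $\det E'^*$ is globally generated and nontrivial, so its degree is at least 16. The slope of $L\otimes E'$ is thus at most $16-16/(n-2)<\mu$.

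Let $\pi_k$ be the holomorphic projection of $\nu$ onto $L\otimes E_k$. The integral $\int\operatorname{tr}(\pi_kR)$ is independent of the metric and equals $16\pi$. By (2.2) it also equals $\int(\Phi_k(\beta)+|\Phi|^2)$. Summing over $k$, we find
$$\int|\Phi|^2=16\pi\,\frac{n-1}n,\qquad\int\Phi_k(\beta)=\frac{16\pi}n.\tag{4.1}$$
So the $k$-th component of $\mathcal B(\Phi)$ pairs positively with $\Phi_k$.

The induced map between the products of the unit spheres of the $V_k$ and of the $V_k^*$ is therefore homotopic to $(\Phi_k)\mapsto(\langle\cdot,\Phi_k\rangle)$. It has degree $\pm1$ and is onto. Also, $\mathcal B$ is equivariant under rescaling of the summands of $\nu$. Hence $\mathcal B(V^\circ)=\prod(V_k^*\setminus0)$. By Sard's theorem $d\mathcal B$ is invertible at some $\Phi\in V^\circ$, and Lemma 2.2 applies. $\square$

**Lemma 4.2.** *For every $s>0$, if $N$ is large enough, then* (A$_s$) *holds for every stable $\Phi$.*

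**Proof:** It suffices to prove (A$_{s/2}$) for $s\ge14$. In this proof the constants $C$ are independent of $n$.

Choose a local holomorphic frame of $L^{-1}$. Each $a\in E^*\setminus0$ then gives a nowhere zero holomorphic section of $\nu^*$. Set $\hat a:=a/|a|$, let $Y$ be the component of $\nabla_\zeta\hat a$ orthogonal to $\hat a$, and set
$$b:=\hat a(\beta),\qquad m_a:=|Y|^2+|b|^2 .$$
By (2.2), $(\log|a|^2)_{\zeta\bar\zeta}=|\Phi|^2+m_a$. Hence (4.1) yields
$$\int m_a=16\pi/n.\tag{4.2}$$
Let $\nabla'$ denote the connections twisted by the dual of the line bundle $\mathbb Ca$. Using (2.2) we get
$$\nabla'_\zeta\hat a=Y,\quad\nabla'_{\bar\zeta}\hat a=0,\quad\nabla'_\zeta b=Y(\beta),\quad\nabla'_{\bar\zeta}Y=b\,\Phi-m_a\hat a.\tag{4.3}$$

*Step 1: the metric $h$ is almost conformally constant.* In this step norms are taken in the hyperbolic metric of $\Sigma$. In this metric $\Sigma$ is glued from 32 regular $3N$-gons with angles $\pi/4$. Their circumradius is $O(\log n)$, and their non-adjacent sides stay a definite distance apart. Hence $\operatorname{diam}\Sigma\le C\log n$. Moreover, a disc of a fixed small radius in the universal cover meets at most eight polygons, so it covers $\Sigma$ at most eight times.

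The form $\beta$ is the derivative of an antiholomorphic map from the disc to the ball. Cauchy's estimates therefore give $|\Phi|+|\nabla\Phi|\le C$. Differentiating (4.3), we obtain
$$\nabla'_{\bar\zeta}\nabla'_\zeta b=(|\Phi|^2-m_a)b+Y(\nabla_{\bar\zeta}\beta),$$
$$\nabla'_\zeta\nabla'_{\bar\zeta}Y\equiv Y(\beta)\Phi+b\nabla_\zeta\Phi-m_aY\pmod{\hat a}.$$
The curvature of $\nabla'$ has operator norm at most $C(1+m_a)$. Thus
$$\Delta_\Sigma m_a\ge-C(m_a+m_a^2).$$
Heinz's mean value inequality (see [W]) states that a nonnegative function satisfying this inequality on a fixed disc, with sufficiently small integral, is bounded at the center by a constant times that integral. By (4.2), $m_a\le C/n$ for all $a$.

Let $h^*$ be the Gram matrix of a basis of $E^*$. Define
$$v_a:=\log|a|^2-\frac1{n-1}\log\det h^*+\mathrm{const},$$
normalized to vanish at a base point of $\Sigma$. This is a smooth function on $\Sigma\times\mathbb P(E^*)$, and
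$$(v_a)_{\zeta\bar\zeta}=m_a-\frac{|\Phi|^2}{n-1}.\tag{4.4}$$

Write $\nabla_\zeta a=Ba$, so that $(v_a)_\zeta=\langle B\hat a,\hat a\rangle-\operatorname{tr}B/(n-1)$. The bound on $m_a$ gives $|\langle Be,e'\rangle|\le Cn^{-1/2}$ for all orthonormal $e,e'$. Applying this also to $(e\pm e')/\sqrt2$, we get $|\langle Be,e\rangle-\langle Be',e'\rangle|\le Cn^{-1/2}$. Hence $|dv_a|\le Cn^{-1/2}$, and
$$|v_a|\le Cn^{-1/2}\log n.\tag{4.5}$$

*Step 2: construction of $\psi$.* On $M_0$ set $k:=\hat a(z)$ and $d_a:=1-|k|^2\ge0$. By (2.3) and (4.3),
$$\nabla'_{\bar\zeta}k=-b,\qquad\nabla'_\zeta k=Y(z)+\Phi(z)k,$$
$$\nabla'_\zeta\nabla'_{\bar\zeta}k=-Y(\beta),\qquad\nabla'_{\bar\zeta}\nabla'_\zeta k=-Y(\beta)-(|\Phi|^2+m_a)k .$$
Therefore
$$|(d_a)_\zeta|^2\le3(m_a+|\Phi|^2),\qquad(d_a)_{\zeta\bar\zeta}\le2(m_a+|\Phi|^2).\tag{4.6}$$
Splitting $\Phi$ into its components along and orthogonal to $\hat a$ gives
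$$|\ell_\zeta|^2=|\Phi(z)|^2\le2m_a+2d_a|\Phi|^2.\tag{4.7}$$

Set $\kappa:=14s^2$ and
$$\psi_a:=s\ell+\kappa v_a+6\kappa^2v_a^2-d_a .$$
For large $n$ we have $2\kappa\le n-1$, and by (4.5) also $\kappa+12\kappa^2v_a\in[\kappa/2,2\kappa]$. Formulas (2.4), (4.4), (4.6), (4.7) yield
$$\begin{aligned}
|(\psi_a)_\zeta|^2&\le6s^2(m_a+d_a|\Phi|^2)+12\kappa^2|(v_a)_\zeta|^2+9(m_a+|\Phi|^2),\\
(\psi_a)_{\zeta\bar\zeta}&\ge(s-1)|\Phi|^2+7s^2m_a+12\kappa^2|(v_a)_\zeta|^2-2(m_a+|\Phi|^2).
\end{aligned}$$
Since $s\ge14$, it follows that
$$|(\psi_a)_\zeta|^2-(\psi_a)_{\zeta\bar\zeta}\le(6s^2d_a-2)|\Phi|^2 .$$

Now let
$$\psi:=\frac1\tau\log\int_{\mathbb P(E^*)}e^{\tau\psi_a}\,da .$$
Denote by $\mathbf E$ the mean with respect to the probability measure proportional to $e^{\tau\psi_a}da$. Then $\psi_\zeta=\mathbf E(\psi_a)_\zeta$ and $\psi_{\zeta\bar\zeta}\ge\mathbf E(\psi_a)_{\zeta\bar\zeta}$.

At every point of $M_0$ we have $\min_ad_a=0$. By (4.5), $\psi_a-s\ell+d_a$ tends to $0$ uniformly as $n\to\infty$. So if $n$ is large and then $\tau$ is large, we have $6s^2\,\mathbf Ed_a\le1$ everywhere. Hence
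$$|\psi_\zeta|^2-\psi_{\zeta\bar\zeta}\le-|\Phi|^2 .$$

Finally, choose $\chi_0\in C^\infty(\Sigma)$ strictly subharmonic near the finitely many zeros of $\Phi$. For small $\varepsilon>0$ the function $\psi/2+\varepsilon\chi_0$ satisfies the strict inequality in (A$_{s/2}$). $\square$

## 5. Embedding in projective space

Consider the set $P:=T\cdot S$. We claim that the map $(T\times S)/T_4\to\mathbb{CP}^n$ is an embedding.

A $T$-orbit through $S$ determines the ratios of the numbers $|x-\omega^k|$, hence $x$ up to inversion in the unit circle. It also determines $[y]$, hence $x^N$. So it determines $x$, which proves injectivity. Further, no nonzero tangent vector of $S$ is tangent to an orbit. For $x\ne0,\infty$ this holds because $S\to\Sigma'$ is unramified. For $x=0,\infty$ it holds because the functions $\log|z_k/z_0|$ define an immersion of $S$.

Thus $P$ is an embedded principal $T$-bundle over $\Sigma$. It has a flat connection whose leaves are the translates of $S$, with holonomy group $T_4$.

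We now deform $P$. Let $\lambda$ be a linear form in $y$ close to $y_0$. Let $\lambda_k$ be its cyclic shifts, so that $\lambda_k$ is close to $y_k$, with indices taken modulo 3. The divisor $D_k:=\{z_k=0\}\subset\Sigma$ consists of four points and maps bijectively onto $\{y_k=0\}\subset\Sigma'$. Let $D_k(\lambda)$ be the nearby divisor that maps onto $\{\lambda_k=0\}$.

Let $g_k$ be a multivalued meromorphic function on $\Sigma$ with divisor $D_k(\lambda)-D_k$ and with multipliers of modulus one. Normalize it so that $\log|g_k|$ has mean zero in the hyperbolic metric. Comparing divisors, we see that
$$\prod_{k\equiv i\ (3)}g_k=c_i\,\frac{\lambda_i}{y_i}$$
for some constants $c_i$. By symmetry, $|c_i|$ does not depend on $i$.

Let $P_\lambda$ be the set of points $[t_0g_0z_0:\dots:t_ng_nz_n]$, with $z\in S$ and $|t_k|=1$, at which $[y]$ equals $[\lambda_0:\lambda_1:\lambda_2](y(z))$. This is again a $\sigma$-invariant flat principal $T$-bundle over $\Sigma$ with holomorphic leaves. It depends smoothly on $\lambda$ and equals $P$ for $\lambda=y_0$. Hence it is embedded for $\lambda$ near $y_0$.

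Let $\mathcal H:=H^1(\Sigma,\mathfrak t)^F$, represented by harmonic forms, and let $\mathcal H_{\mathbb Z}$ be the lattice of classes with trivial exponential in $H^1(\Sigma,T)$. The holonomy of $P_\lambda$ is that of $P$ multiplied by $\exp\alpha(\lambda)$. Here $\alpha(\lambda)\in\mathcal H$ is continuous in $\lambda$, and $\alpha(y_0)=0$.

**Lemma 5.1.** *There are forms $\lambda$ arbitrarily close to $y_0$ for which the positive multiples of $\alpha(\lambda)$ are dense in $\mathcal H/\mathcal H_{\mathbb Z}$.*

**Proof:** By the theorems of Baire and Kronecker, it suffices to show that no nonzero linear functional of $\alpha(\lambda)$ is constant on an open set of forms $\lambda$.

Taking the component with index $0$ identifies $\mathcal H$ with the kernel of the trace $H^1(\Sigma,\mathbb R)\to H^1(\Sigma',\mathbb R)$. Up to sign, $\alpha(\lambda)$ then becomes the Abel–Jacobi image of $D_0(\lambda)-D_0$. A linear functional of $\alpha(\lambda)$ therefore has the form
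$$\operatorname{Re}\int_{D_0}^{D_0(\lambda)}\phi,\qquad \phi\in H^0(K_\Sigma),$$
and it is the zero functional if $\phi$ is $\sigma^3$-invariant.

Suppose this function is constant on an open set. Then so is the integral itself, since it is holomorphic in $\lambda$. Move the line $\{\lambda=0\}$ in a generic pencil with parameter $t$, and let $p_1(t),\dots,p_4(t)$ be the points of $D_0(\lambda)$. Then $\sum p_i^*\phi=0$, and this identity persists under analytic continuation.

Continue it to a neighborhood of the line of the pencil through a branch point of $\Sigma\to\Sigma'$. By genericity, this line is transversal to $\Sigma'$ and contains no other branch point. A small loop around it replaces one $p_i$ by $\sigma^{\pm3}p_i$ and leaves the other three unchanged. Hence $\phi$ is $\sigma^3$-invariant. $\square$

The action of $T$ gives a holomorphic bundle map $\mathfrak t\otimes\mathcal O\to\nu$, which we indicate by the subscript $\nu$.

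**Lemma 5.2.** *The map $\mathcal H\to H^1(\nu)^F$, $\alpha\mapsto[\alpha^{0,1}_\nu]$, is onto.*

**Proof:** We have $\mathcal H\simeq H^1(\mathfrak t\otimes\mathcal O)^F$. By Serre duality, it suffices to show that an element of $V$ annihilating $\mathfrak t$ is zero.

Write such an element as $(c_0,\dots,c_n)$, with $c_k\in H^0(K_\Sigma\otimes L^{-1})$. Its value on $\theta\in\mathfrak t$ is $4i\sum\theta_k\phi_k$, where the holomorphic forms $\phi_k:=(x-\omega^k)c_k$ are permuted cyclically by $\sigma$.

If all these values vanish, then $\phi_k$ depends only on $k$ modulo 3. So $\phi_0$ is $\sigma^3$-invariant and descends to the quartic $\Sigma'$. There it vanishes to order four at each of the four points $y_0=0$. Since $\deg K_{\Sigma'}=4$, it is zero. Hence all $\phi_k$ vanish. $\square$

We can now prove the main theorem.

**THEOREM 5.3.** *For every integer $r\ge2$ there is $n_0$ with the following property. For every $n\ge n_0$ with $n\equiv2\pmod3$, there is a pseudoconvex domain $\Omega\subset\mathbb{CP}^n$ whose boundary is a closed connected embedded hypersurface of class $C^r$ with Levi form of rank exactly $n-2$ at every point. The domain is diffeomorphic to a ball bundle over a closed surface.*

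**Proof:** We may assume $r\ge6$. By Lemmas 4.1 and 4.2, for large $n$ there is an $F$-invariant model on $(\Sigma,\nu)$ satisfying (A$_{2r}$) and (B). Fix it. By Lemma 5.2, there are $\alpha_*\in\mathcal H$ and a smooth invariant section $\xi$ of $\nu$ with
$$(\alpha_*)^{0,1}_\nu+\bar\partial\xi=\beta.\tag{5.1}$$

*The tubes.* Let $\lambda$ be near $y_0$, let $\alpha\in\mathcal H$ be near $\alpha_*$, and let $\varepsilon>0$ be small. If $s(\zeta)$ is a local holomorphic leaf of $P_\lambda$, call
$$\zeta\mapsto\exp\Big(\varepsilon\int^\zeta\alpha\Big)\cdot s(\zeta)$$
a *twisted leaf*. The twisted leaves define a second $\sigma$-invariant flat connection on $P_\lambda$. Its holonomy is that of $P$ multiplied by $\exp(\alpha(\lambda)+\varepsilon\alpha)$.

Identify the pull-back of $\nu$ to $P_\lambda$ with the Fubini–Study orthogonal complement of the holomorphic leaves. We do this equivariantly under $T$ and $\sigma$, smoothly in $\lambda$, and canonically for $\lambda=y_0$. For $q$ in a twisted leaf and $|z|\le2$, set
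$$\Psi(q,z):=\operatorname{Exp}_q\big(\varepsilon(z+\xi)\big).$$

Choose local holomorphic coordinates $(\zeta,w)$ on $\mathbb{CP}^n$, depending smoothly on $\lambda$, in which $s(\zeta)=(\zeta,0)$. The map
$$(\zeta\circ\Psi,\ \varepsilon^{-1}w\circ\Psi)\tag{5.2}$$
extends smoothly to $\varepsilon=0$. At $(\lambda,\varepsilon,\alpha)=(y_0,0,\alpha_*)$ it equals
$$\Big(\zeta,\ z+\xi+\Big(\int^\zeta\alpha_*\Big)_\nu\Big)$$
in the corresponding holomorphic frame of $\nu$. By (5.1), this is a $J_0$-holomorphic chart.

Hence, for parameters near $(y_0,0,\alpha_*)$, the map $\Psi$ is a local diffeomorphism. The complex structure $J$ that it pulls back is as $C^\infty$-close to $J_0$ as we wish. Any two twisted leaves over a disc differ by an element of $T$, so $J$ is well defined on $\{|z|<2\}\subset\nu$ over $\Sigma$. It is $F$-invariant because $\sigma$ permutes the twisted leaves. Fix a neighborhood of $(y_0,0,\alpha_*)$ on which Theorem 3.1 applies to $J$.

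*Closing up.* Fix a small $\varepsilon_0>0$, and fix $\lambda$ close to $y_0$ as in Lemma 5.1. There are arbitrarily large integers $p$ and forms $\alpha$ arbitrarily close to $\alpha_*$ such that
$$p\,\alpha(\lambda)+\varepsilon_0\alpha\in\mathcal H_{\mathbb Z}.$$
Put $\varepsilon:=\varepsilon_0/p$. The holonomy of the twisted connection then lies in the finite group $T_{4p}$. So a twisted leaf $S'$ is a closed connected surface that finitely covers $\Sigma$.

*Injectivity.* Suppose $\Psi(q,z)=\Psi(q',z')$ with $q,q'\in S'$. Then $\operatorname{dist}(q,q')\le C\varepsilon$. Since $P_\lambda$ is embedded, we can write $q'=tq''$, where $q''$ is close to $q$ on the same local sheet of $S'$, and
$$\operatorname{dist}(t,1)\le C\varepsilon=C\varepsilon_0/p .$$
The constant $C$ is uniform in the parameters. But $t\in T_{4p}$, and the nontrivial elements of $T_{4p}$ are at distance at least $c/p$ from $1$. If $\varepsilon_0<c/C$, then $t=1$. The two points then lie in a single chart (5.2), and therefore coincide.

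Finally, let $u$ be given by Theorem 3.1. Pull $\Omega_u$ back to the cover $S'\to\Sigma$, and let $\Omega$ be its image under $\Psi$. Since $\Psi$ is an open $J$-holomorphic embedding, $\Omega$ has the required properties. $\square$

## 6. Applications of Theorem 5.3

In a Stein manifold, a strictly pseudoconvex boundary point supplies local peak functions. The first corollary shows that in projective space there may be none at all.

**Corollary 6.1.** *Let $\Omega$ be as in Theorem 5.3, with $r\ge3$. Then $\partial\Omega$ is foliated by complex curves. No point of $\partial\Omega$ is a local peak point for plurisubharmonic functions on $\Omega$ that are continuous up to the boundary.*

**Proof:** The foliation exists because the Levi rank is constant. Let $\varphi$ be a function of the stated kind near $q\in\partial\Omega$. Translate a small disc in the leaf through $q$ into $\Omega$ and pass to the limit. This shows that $\varphi$ is subharmonic on the disc. Hence it has no strict maximum at $q$. $\square$

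The second corollary concerns the hypothesis in the criterion of [FS], [AB].

**Corollary 6.2.** *For every $r\geq 2$ and infinitely many $n$, there is a pseudoconvex domain in $\mathbb{CP}^n$ with $C^r$ boundary and positive Diederich–Fornæss index that has no strictly pseudoconvex boundary point. Its index is at most $1-1/n$.*

**Proof:** Take the domain of Theorem 5.3. By [OS], every pseudoconvex domain in $\mathbb{CP}^n$ with $C^2$ boundary has positive index. The upper bound follows from Corollary 1.2 in [FS]. $\square$
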